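\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{cite}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dx}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\TV}{\mathrm{TV}}

\newtheorem{assumption}{Assumption}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\title{Shock motion, spectral gap and mixing\\ in ASEP with open boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
We consider the asymmetric simple exclusion process on $L$ sites with a reservoir at each end, for any non-zero asymmetry. On the coexistence line the system contains one shock. We prove that, from every initial configuration, its position converges on the time scale $L^2$ to the reflected Brownian motion predicted by domain wall theory. Moreover, the shock position is the only slow variable: the transition probabilities of the whole particle system are described, in total variation, by those of this Brownian motion. This gives the limit profile of the mixing and all low-lying eigenvalues of the generator, and it confirms the spectral gap found by Bethe ansatz. In the low and high density phases we prove cutoff at an explicit time.
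\end{abstract}

\section{Introduction}

The asymmetric simple exclusion process (ASEP) is the basic example of a driven lattice gas. Particles on a one-dimensional lattice jump to the right with rate $p$ and to the left with rate $q<p$, and jumps onto occupied sites are suppressed. The case $q=0$ is called TASEP. On large scales the density follows the Burgers equation~\cite{AV87}, whose solutions develop shocks. This paper is about the motion of a shock in a finite system, and about the way in which this motion controls the approach to stationarity.

On $\Z$, a shock inherits its fluctuations from the two characteristics which meet in it. For Bernoulli initial data they are Gaussian and of order $t^{1/2}$~\cite{FF94}. Ferrari and Nejjar~\cite{FN15} showed for TASEP that the mechanism persists without initial randomness. The two characteristics then carry asymptotically independent fluctuations of order $t^{1/3}$, see also~\cite{FGN19}.

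Now let the particles move on $L$ sites between two reservoirs, of densities $\rho_-<1/2<\rho_+$. The characteristics come from the reservoirs, and the shock between them has velocity proportional to $1-\rho_--\rho_+$. The set $\rho_-+\rho_+=1$, where it vanishes, is the coexistence line between the low and the high density phase~\cite{DEHP93,SD93}. The \emph{domain wall theory} of Kolomeisky, Sch\"utz, Kolomeisky and Straley~\cite{KSKS98} replaces the whole system by a single random walk, the shock, reflected at both ends. Dudzi\'nski and Sch\"utz~\cite{DS00} argued that this walk even gives the bottom of the relaxation spectrum. On the coexistence line, with $\rho=\rho_-$, the predicted spectral gap is
\begin{equation}\label{eqGapIntro}
(p-q)\frac{\rho(1-\rho)}{1-2\rho}\,\frac{\pi^2}{L^2}\,(1+o(1)).
\end{equation}
De Gier and Essler~\cite{dGE06,dGE08} obtained the same value from a non-rigorous analysis of the Bethe equations.

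The static part of this picture is well understood, see~\cite{SY26} and the references there. Less is known about the dynamics. If the densities and the asymmetry satisfy special algebraic relations, certain product measures with shocks evolve exactly as random walks~\cite{BS02,KJS03,Sch23}, see also~\cite{Bal26}. For general parameters, Gantert, Nestoridi and Schmid~\cite{GNS23} proved that the mixing time has order $L$ in the low and high density phases. They conjectured cutoff there and left the coexistence line open. For TASEP, Elboim and Schmid~\cite{ES24} used last passage percolation to prove this cutoff, and to show that on the coexistence line the mixing time is $L^2$ up to constant factors.

Here we prove the domain wall picture on the coexistence line, and in the critical window around it, for all $q<p$ and all boundary rates. Theorem~\ref{ThmShock} states that the shock converges to a reflected Brownian motion. Theorem~\ref{ThmRelax} identifies the transition probabilities of the particle system in total variation, and with them the low-lying eigenvalues, in particular \eqref{eqGapIntro}. To our knowledge these results are new even for TASEP. Theorem~\ref{ThmCutoff} establishes cutoff in the entire low and high density phases.

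The proofs use neither last passage percolation nor the Bethe ansatz. We couple the process with two stationary Bernoulli systems $\eta^-\leq\eta^+$ of densities $\rho_-$ and $\rho_+$. After a time of order $L$ it lies between them. We number the sites where $\eta^-$ and $\eta^+$ differ, so that the labels form a window in $\Z$ which moves as particles enter and leave. In this window the shock stands still, unless an end of the window pushes it. The window is driven by the difference of two currents. Each of them is generated near the reservoir where its characteristics start, so that, as in~\cite{FN15}, they are independent. This gives the reflected Brownian motion. To pass to total variation we construct a coupling under which two systems with nearby shocks become equal.

The description of a shock through labelled discrepancies is due to Ferrari, Kipnis and Saada~\cite{FKS91}, and related label processes appear in~\cite{BS10}. Currents of second class particles were used to bound mixing times in~\cite{GNS23}. We apply G\"artner's exponential transformation~\cite{Gar88} to the labels. It is a known tool for the mixing of ASEP on a closed segment, see e.g.~\cite{LL19}.

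\subsubsection*{Outline}
Section~\ref{sectResults} contains a general theorem on Markov chains, the definition of the model, and the main results. The general theorem is proven in Section~\ref{sectGeneric}. In Section~\ref{sectASEP} we analyze the shock and verify the assumptions of that theorem. Section~\ref{sectCutoff} treats the low and high density phases.

\section{Models and main results}\label{sectResults}

\subsection{Markov chains with one slow variable -- general statement}
Fix $D>0$ and $u\in\R$. Let $Z$ be the diffusion on $[0,1]$ with generator $D\partial_x^2+u\partial_x$ and reflection at $0$ and $1$. Denote by $g_t(x,y)$ its transition density and by $\mu(y)\propto e^{uy/D}$ its stationary density. For $t>0$ the function $r_t(x,y)=g_t(x,y)/\mu(y)$ is smooth on $[0,1]^2$. The generator has the simple eigenvalues $-E_k$, where
\begin{equation}
E_0=0,\qquad E_k=D\pi^2k^2+\frac{u^2}{4D},\quad k\geq1.
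\end{equation}

For each $L$ let $(\eta_t)$ be an irreducible continuous time Markov chain on a finite set $\Omega_L$, with semigroup $P_t$ and stationary law $\mu_L$. Set
\[
d_L(t)=\max_{\eta\in\Omega_L}\|P_t(\eta,\cdot)-\mu_L\|_{\TV}.
\]
Let $\Lambda_0=0,\Lambda_1,\Lambda_2,\ldots$ be the eigenvalues of its generator, listed with algebraic multiplicity and by decreasing real part. We do not assume reversibility. Finally, let $x_L:\Omega_L\to[0,1]$ be a function. The next two assumptions are required along every subsequence of values of $L$.

\begin{assumption}\label{A1}
If $\eta_0$ is deterministic and $x_L(\eta_0)\to x$, then for each $t>0$ the variable $x_L(\eta_{tL^2})$ converges in law to $Z_t$, where $Z_0=x$.
\end{assumption}

\begin{assumption}\label{A2}
If $x_L(\eta)$ and $x_L(\eta')$ converge to the same point of $(0,1)$, then $\|P_{tL^2}(\eta,\cdot)-P_{tL^2}(\eta',\cdot)\|_{\TV}\to0$ for each $t>0$.
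\end{assumption}

\begin{thm}\label{ThmGeneric}
Under Assumptions~\ref{A1} and~\ref{A2}, for every $t>0$,
\begin{equation}\label{eqLocal}
\lim_{L\to\infty}\max_{\eta}\sum_{\eta'}\big|P_{tL^2}(\eta,\eta')-r_t(x_L(\eta),x_L(\eta'))\,\mu_L(\eta')\big|=0
\end{equation}
and
\begin{equation}\label{eqProfile}
\lim_{L\to\infty}d_L(tL^2)=\max_{0\leq x\leq1}\frac12\int_0^1|g_t(x,y)-\mu(y)|\,\dx y.
\end{equation}
For each fixed $k$, the eigenvalue $\Lambda_k$ is real and simple for large $L$, and
\begin{equation}\label{eqSpectrum}
\lim_{L\to\infty}L^2\Lambda_k=-E_k.
\end{equation}
\end{thm}

\subsection{Application to ASEP on the coexistence line}
The open ASEP has state space $\Omega_L=\{0,1\}^{\{1,\ldots,L\}}$. We fix the unit of time by $p-q=1$, with $q\geq0$. If site $1$ is empty it is filled with rate $\alpha>0$, and if it is occupied it is emptied with rate $\gamma\geq0$. Site $L$ is emptied with rate $\beta>0$ and filled with rate $\delta\geq0$. The parameters $p,q,\gamma,\delta$ are fixed throughout. For $s\in(0,1)$ put
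\[
\alpha_s=s+\frac{\gamma s}{1-s},\qquad \beta_s=1-s+\frac{\delta(1-s)}{s}.
\]
A direct computation shows that the Bernoulli measure of density $s$ is stationary if $(\alpha,\beta)=(\alpha_s,\beta_s)$. Define $\rho_-\in(0,1/2)$ by $\alpha=\alpha_{\rho_-}$ if $\alpha<\alpha_{1/2}$, and set $\rho_-=1/2$ otherwise. Likewise define $\rho_+\in(1/2,1)$ by $\beta=\beta_{\rho_+}$ if $\beta<\beta_{1/2}$, and set $\rho_+=1/2$ otherwise.

We allow $\alpha,\beta$ to depend on $L$ in such a way that, for some $\rho\in(0,1/2)$ and $u\in\R$,
\begin{equation}\label{eqCritical}
\rho_-=\rho+\Or(L^{-1}),\quad \rho_+=1-\rho+\Or(L^{-1}),\quad L(1-\rho_--\rho_+)\to u.
\end{equation}
Fixed parameters on the coexistence line have $u=0$. Set
\[
v=1-2\rho,\qquad D=\frac{\rho(1-\rho)}{1-2\rho}.
\]
The height function $h$ of $\eta$ is defined on $\{0,\ldots,L\}$, up to a constant, by $h(x)-h(x-1)=1-2\eta(x)$. We define the shock position of any configuration as
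\begin{equation}\label{eqxL}
x_L(\eta)=\frac12+\frac{c_+-c_-}{2vL}\in[0,1],
\end{equation}
where $c_-=\min_y\{h(y)+vy\}$ and $c_+=\min_y\{h(y)+v(L-y)\}$. If $\eta$ has density $\rho$ to the left of $xL$ and density $1-\rho$ to its right, then $x_L(\eta)\to x$. In general, $x_L(\eta)$ is the place where the shock is found after the initial hydrodynamic evolution.

\begin{thm}[Motion of the shock]\label{ThmShock}
Assume \eqref{eqCritical}, and take any initial configurations with $x_L(\eta_0)\to x$. Then $x_L(\eta_{tL^2})$ converges in law to $Z_t$ with $Z_0=x$, as a process, uniformly for $t$ in compact subsets of $(0,\infty)$.

Moreover, for each $t>0$ one can couple $\eta_{tL^2}$ with Bernoulli configurations $\eta^\pm$ of densities $\rho_\pm$ such that the following holds with probability tending to one. There is an interval of length $(\log L)^3$, at distance $o(L)$ from $Lx_L(\eta_{tL^2})$, such that $\eta_{tL^2}$ equals $\eta^-$ to its left and $\eta^+$ to its right.
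\end{thm}

\begin{thm}[Transition probabilities and spectrum]\label{ThmRelax}
Assume \eqref{eqCritical}. Then the open ASEP and the function \eqref{eqxL} satisfy Assumptions~\ref{A1} and~\ref{A2}, so that all conclusions of Theorem~\ref{ThmGeneric} hold.
\end{thm}

For $u=0$ one has $g_t(x,y)=1+\vartheta(y-x)+\vartheta(y+x)$ with $\vartheta(y)=\sum_{k\geq1}e^{-E_kt}\cos(k\pi y)$. By the triangle inequality the maximum in \eqref{eqProfile} is then attained at $x=0$, and we get the following.

\begin{cor}[On the coexistence line]
If $\rho_-=1-\rho_+=\rho<1/2$, then
\[
L^2\Lambda_k\to-\frac{\rho(1-\rho)}{1-2\rho}\pi^2k^2,\qquad
d_L(tL^2)\to\int_0^1\Big|\sum_{k\geq1}e^{-D\pi^2k^2t}\cos(k\pi y)\Big|\,\dx y.
\]
\end{cor}

\subsection{The low and high density phases}
\begin{thm}[Cutoff]\label{ThmCutoff}
Let all rates be fixed, with $\rho_-+\rho_+\neq1$, and set
\[
t_*=\frac{\max\{1-2\rho_-,\,2\rho_+-1\}}{(\rho_+-\rho_-)\,|1-\rho_--\rho_+|}\,L.
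\]
For every $\e\in(0,1)$ we have $d_L((1-\e)t_*)\to1$ and $d_L((1+\e)t_*)\to0$.
\end{thm}

For TASEP this is the result of~\cite{ES24}. The only case not covered by our theorems is $\rho_-=\rho_+=1/2$, the closure of the maximal current phase. We do not determine the spectral gap outside the window \eqref{eqCritical}.

\section{Proof of Theorem~\ref{ThmGeneric}}\label{sectGeneric}

Let $Q_t$ be the semigroup of $Z$. By Assumption~\ref{A1} and compactness, for continuous $f$ we have $P_{tL^2}(f\circ x_L)-(Q_tf)\circ x_L\to0$ uniformly on $\Omega_L$. Hence every limit point of the law of $x_L$ under $\mu_L$ is stationary for $Z$, and so equals $\mu$. It follows that the range of $x_L$ becomes dense in $[0,1]$. It also follows that, in stationarity, $(x_L(\eta_0),x_L(\eta_{sL^2}))$ converges in law to $(Z_0,Z_s)$ with $Z$ stationary.

\begin{proof}[Proof of \eqref{eqLocal} and \eqref{eqProfile}]
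Suppose that \eqref{eqLocal} fails. Then along a subsequence there are functions $|f_L|\leq1$ and states $\zeta_L$ with $x_L(\zeta_L)\to x$ such that, for some $\e>0$,
\begin{equation}\label{eqContra}
\big|P_{tL^2}f_L(\zeta_L)-\mu_L[r_t(x,x_L)f_L]\big|\geq\e.
\end{equation}
Choose $s\in(0,t)$ so small that $\E|r_{t-s}(x,Z_0)-r_t(x,Z_s)|<\e/2$ for stationary $Z$. By Assumption~\ref{A2}, $P_{sL^2}f_L$ is asymptotically an equicontinuous function of $x_L$ on compact subsets of $(0,1)$. Thus, along a further subsequence, there is a continuous $\psi:(0,1)\to[-1,1]$ such that $P_{sL^2}f_L(\eta)\to\psi(y)$ whenever $x_L(\eta)\to y\in(0,1)$. Then
\begin{align*}
\lim P_{tL^2}f_L(\zeta_L)&=\int_0^1 g_{t-s}(x,y)\psi(y)\,\dx y=\lim\mu_L\big[r_{t-s}(x,x_L)\,P_{sL^2}f_L\big]\\
&=\lim\E_{\mu_L}\big[r_{t-s}(x,x_L(\eta_0))f_L(\eta_{sL^2})\big].
\end{align*}
In the last expectation we may replace the first factor by $r_t(x,x_L(\eta_{sL^2}))$, at a cost less than $\e/2$ for large $L$. This contradicts \eqref{eqContra}.

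By \eqref{eqLocal}, $\|P_{tL^2}(\eta,\cdot)-\mu_L\|_{\TV}=\frac12\mu_L[|r_t(x_L(\eta),x_L)-1|]+o(1)$ uniformly in $\eta$. This gives \eqref{eqProfile}.
\end{proof}

\begin{proof}[Proof of the statement on eigenvalues]
Define $A:C^1[0,1]\to\ell^\infty(\Omega_L)$ and $B:\ell^\infty(\Omega_L)\to C^1[0,1]$ by $Af=f\circ x_L$ and $(Bf)(x)=\mu_L[r_1(x,x_L)f]$. Their norms are bounded in $L$, and \eqref{eqLocal} says that $\|P_{L^2}-AB\|\to0$. The functions $y\mapsto\partial_x^ir_1(x,y)f(y)$, with $i=0,1$ and $\|f\|_{C^1}\leq1$, are uniformly Lipschitz. Hence $BA\to Q_1$ in operator norm on $C^1[0,1]$. There $Q_1$ is compact, and its non-zero eigenvalues are the $e^{-E_k}$, all simple.

Fix $k$ and $R\in(e^{-E_{k+1}},e^{-E_k})$. Remove from $\{|z|\geq R\}$ small open discs centered at $e^{-E_0},\ldots,e^{-E_k}$. On the remaining set $(z-BA)^{-1}$ is bounded uniformly for large $L$. The same then holds for
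\[
(z-AB)^{-1}=z^{-1}\big(1+A(z-BA)^{-1}B\big),
\]
and therefore for $(z-P_{L^2})^{-1}$. The Riesz projections of $P_{L^2}$ and $AB$ associated with each disc differ by $o(1)$ in norm, and so do those of $BA$ and $Q_1$. Also, $AB$ and $BA$ have the same non-zero eigenvalues with the same multiplicities. So $P_{L^2}$ has exactly one eigenvalue in each disc, counted with multiplicity, and no other eigenvalue of modulus at least $R$.

The eigenvalues of $P_{L^2}$ are the $e^{L^2\Lambda_i}$. The $\Lambda_i$ and the discs are invariant under complex conjugation, so the unique $\Lambda_i$ belonging to a disc is real. Since the discs are arbitrarily small, \eqref{eqSpectrum} follows.
\end{proof}

\section{Results on the open ASEP}\label{sectASEP}

An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $\Or(L^{-k})$ for every $k$, uniformly in the initial data. Polynomially many such events can be intersected. All times are tacitly restricted to $[-L^3,L^3]$. We write $|\eta|$ for the number of particles, and we use the scales
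\[
\kappa=\lceil(\log L)^2\rceil,\quad n=\lceil L^{1/100}\rceil,\quad T=\lceil L^{1.1}\rceil,\quad t_0=2T.
\]

Two results on ASEP on $\Z$ will be used. Here, and below, a jump from $x$ to $x+1$ raises $h(x)$ by $2$, and the reverse jump lowers it by $2$.
\begin{itemize}
\item[(R1)] If $h(x,0)=|x|$, then $h(\lfloor wt\rfloor,t)/t\to(1+w^2)/2$ in probability for $|w|\leq1$~\cite{AV87}.
\item[(R2)] For Bernoulli initial data of density $\rho$, the variance of $h(\lfloor(1-2\rho)t\rfloor,t)-h(0,0)$ is $\Or(t^{2/3})$ as $t\to\infty$~\cite{BS10}.
\end{itemize}

\subsection{Coupling and stationary systems}
All systems are built from the same independent Poisson processes of marks. At a position $0<x<L$, up-marks of rate $p$ replace $h(x)$ by $\min\{h(x-1),h(x+1)\}+1$, and down-marks of rate $q$ replace it by $\max\{h(x-1),h(x+1)\}-1$. At $0$, up- and down-marks of rates $\alpha,\gamma$ replace $h(0)$ by $h(1)+1$ and $h(1)-1$. At $L$, up- and down-marks of rates $\beta,\delta$ replace $h(L)$ by $h(L-1)+1$ and $h(L-1)-1$. Up-marks of different rates at the same boundary are taken to be nested. We always choose the additive constant so that $h(x)-x$ is even. We use the following standard facts.
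\begin{itemize}
\item The order $h\leq h'$ is preserved if $h'$ uses all up-marks of $h$. In particular, with equal marks $\max|h-h'|$ does not increase.
\item The order $\eta\leq\eta'$ is preserved if $\eta'$ uses all up-marks of $\eta$ at $0$, and $\eta$ uses all up-marks of $\eta'$ at $L$.
\item \emph{Finite speed:} for a constant $V$, except with probability $2e^{-t}$, $h(x,t)$ is determined by the initial data and the marks within distance $Vt$ of $x$.
\item \emph{Reflection:} the map $h(x)\mapsto h(L-x)$ exchanges the two boundaries, and particles with holes.
\end{itemize}

Let $\eta^s$, with height $h^s$, be the stationary system with rates $\alpha_s,\beta_s$. A suitable finite sequence of marks empties every configuration, so $\eta^s_t$ is a function of the marks before time $t$. It is Bernoulli of density $s$ and non-decreasing in $s$. We abbreviate $\eta^\pm=\eta^{\rho_\pm}$ and $h^\pm=h^{\rho_\pm}$.

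\begin{lem}\label{LemStat}
Let $\e>0$ and let $s$ stay in a compact subset of $(0,1)$. W.o.p., for all $x,y,t$ and $r\geq0$,
\begin{multline*}
|h^s(x,t+r)-h^s(y,t)-2s(1-s)r-(1-2s)(x-y)|\\
\leq L^\e\big((1+r+|x-y|)^{1/2}+rL^{-1/2}\big).
\end{multline*}
\end{lem}
\begin{proof}
W.o.p.\ no position has more than $\kappa$ marks in a unit of time. So it suffices, for fixed arguments and each $k$, to bound the $k$-th moment norm of the left side by a constant times the bracket. At a fixed time, $h^s(x)-h^s(y)$ is a sum of i.i.d.\ variables. Hence we may take $x=y$ and, for $2\leq r\leq L/2$, replace $h^s(x,t+r)-h^s(x,t)$ by its average over $\lfloor r\rfloor$ neighboring bulk positions, at a cost $\Or(r^{1/2})$. This average is a martingale of norm $\Or(1)$ plus the time integral of the average of $\lfloor r\rfloor$ local drifts. By stationarity the integrand is $2s(1-s)+\Or(r^{-1/2})$ in norm. The case $r<2$ is trivial, and longer intervals are cut into pieces of length at most $L/2$.
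\end{proof}

\subsection{No-overtaking results}
Consider three coupled systems $\eta^1\leq\eta^2\leq\eta^3$, and set $\nu=(h^1-h^3)/2$. A site $y$ with $\eta^1(y)\neq\eta^3(y)$ is a \emph{discrepancy}, and its \emph{label} is $\nu(y)$. The labels are $a+1,\ldots,b$, where
\[
a(t)=\nu(0,t),\qquad b(t)=\nu(L,t).
\]
We call $[a,b]$ the window. A label is \emph{occupied} if $\eta^2$ has a particle at its site, and \emph{vacant} otherwise. A bulk mark between two adjacent discrepancies with labels $j,j+1$ is a \emph{ring at $j$}. It leaves $h^1,h^3$ unchanged and acts on the two labels as on two sites of ASEP. Any other bulk mark may move a discrepancy, but changes neither its label nor its occupation.

Given a starting time, let $\cB$ be generated by the states at that time and by the subsequent paths of $h^1,h^3$, boundary marks, and times and positions of bulk marks. Whether a mark is a ring is decided by the past of $(h^1,h^3)$, and the direction of a ring has no effect on this pair. So, given $\cB$, the rings are independently up-marks with probability $p/(p+q)$.

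For $a\leq j\leq b$, let $M_j$ be the number of vacant labels larger than $j$. A ring at $j$ replaces $M_j$ by $\max\{M_{j+1},M_{j-1}-1\}$ if it is an up-mark, and by $\min\{M_{j+1}+1,M_{j-1}\}$ otherwise. Define
\[
\tau=\frac pq,\quad \Pi(x,y)=\frac{qx+py}{p+q}\quad\text{if }q>0,
\]
and $\tau=4$, $\Pi(x,y)=\max\{x/\tau,y\}$ if $q=0$. Then $\Pi$ is monotone, positively homogeneous and subadditive, and
\[
\Pi(1,1)=\Pi(\tau,\tau^{-1})=1,\qquad \theta:=\Pi(\tau^{1/2},\tau^{-1/2})<1.
\]
Checking the three possible values of $M_{j-1}-M_{j+1}$, one finds that the mean of $\tau^{M_j}$ after a ring at $j$ equals $\Pi(\tau^{M_{j-1}},\tau^{M_{j+1}})$. Thus $W_j=\tau^{M_j}-1$ satisfies
\begin{equation}\label{eqRing}
\E[W_j^{\rm new}\,|\,\cB]\leq\Pi\big(\E[W_{j-1}|\cB],\,\E[W_{j+1}|\cB]\big).
\end{equation}
For $q>0$ this uses linearity, while for $q=0$ nothing is random given $\cB$. W.o.p.\ there are only polynomially many marks. Their times are $\cB$-measurable, so union bounds over all times are allowed below.

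\begin{lem}\label{LemOvertake}
Let $\eta^1,\eta^2$ use the same marks. Let $\eta^3$ use additional up-marks at $0$, and a subset of the up-marks at $L$. Normalize the three heights to agree at position $0$ at the starting time. Then w.o.p., at all later times and all sites $y$,
\[
h^3(y,t)-h^2(y,t)\geq\kappa\quad\Longrightarrow\quad\eta^1_t(y)=\eta^2_t(y).
\]
\end{lem}
\begin{proof}
Put $G_j=(h^1(x)-h^2(x))/2$ for any $x$ with $\nu(x)=j$. Then $G_j-G_{j-1}$ is the occupation of label $j$. Set $U_j=\tau^{G_j}-\tau^{G_a}\geq0$. We claim that $\E[U_j|\cB]\leq\tau^j$ on the window, at all times.

Initially this holds since $G_j\leq j$. At a ring, $U$ satisfies \eqref{eqRing} with $j-1$ and $j+1$ exchanged, and $\Pi(\tau^{j+1},\tau^{j-1})=\tau^j$. A mark at $0$ may delete the first label, which can only increase $G_a$, or it may create a vacant label, and then $U=0$ at the new end. In both cases the other $G_j$ are unchanged. A mark at $L$ may delete the last label, or vacate it, which lowers $G_b$, or create a vacant label, which gives $U_{b+1}=U_b$. This proves the claim.

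If the label $j$ of site $y$ is occupied, then $U_j\geq(1-\tau^{-1})\tau^{G_j}$. Also $G_j-j=(h^3(y)-h^2(y))/2$. Markov's inequality and a union bound finish the proof.
\end{proof}

\begin{cor}\label{CorForget}
Let $\rho_-$ stay in a compact subset of $(0,1/2)$. Let $\tilde\eta$ use the marks of $\eta^-$ and be empty at time $s$. W.o.p.\ we have $\tilde\eta_t(1)=\eta^-_t(1)$ for all $t\geq s+n$, and $\tilde\eta_t=\eta^-_t$ for all $t\geq s+3L/(1-2\rho_-)$.
\end{cor}
\begin{proof}
Apply Lemma~\ref{LemOvertake} to $\tilde\eta\leq\eta^-\leq\eta^{1/2}$. Up to the error in Lemma~\ref{LemStat}, the difference $h^{1/2}-h^-$ at $(y,t)$ is $(1-2\rho_-)^2(t-s)/2-(1-2\rho_-)y$.
\end{proof}

From now on, unless Lemma~\ref{LemOvertake} is invoked, the outer systems are $\eta^{s_-}\leq\eta^{s_+}$ for some $s_-<s_+$, and the middle system has the rates $\alpha_{s_-},\beta_{s_+}$. Then labels can be deleted at both ends. New labels are vacant at the left end and occupied at the right end. Let $K=M_a$ be the number of vacant labels and define the \emph{shock label}
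\[
m=a+K.
\]
It increases by one when an occupied label is deleted on the left, and it decreases by one when a vacant label is deleted on the right. Nothing else changes it.

\begin{lem}\label{LemFront}
Suppose that all labels are occupied at time $s$. W.o.p., for all $t\geq s$, no label larger than $\max_{[s,t]}a+\kappa$ is vacant at time $t$.
\end{lem}
\begin{proof}
Fix $t$ and let $A=\max_{[s,t]}a$, which is $\cB$-measurable. We claim that $\E[W_j|\cB]\leq N\tau^{A-j}$ during $[s,t]$, where $N$ is the number of labels created on the left so far. Initially $W=0$. Rings preserve the bound by \eqref{eqRing}. Deletions, and creations on the right, do not increase any $W_j$, and always $W_b=0$. A creation on the left gives $W_{a-1}=\tau W_a+\tau-1$, and $\tau-1\leq\tau^{A-(a-1)}$. This proves the claim. Now apply Markov's inequality at $j=A+\kappa$.
\end{proof}

\subsection{Relaxation of the labels}
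In this and the next subsection we assume \eqref{eqCritical} and take $s_\pm=\rho_\pm$, so that the middle system is the open ASEP itself. By Lemma~\ref{LemStat}, w.o.p.\ at all times,
\begin{equation}\label{eqWindow}
\nu(x,t)-a(t)=vx+\Or(L^{0.51}),\qquad b(t)-a(t)=vL+\Or(L^{0.51}).
\end{equation}

\begin{lem}\label{LemDecay}
W.o.p.\ the following holds for all integers $s$ and all families $\psi_j(t)\geq0$, with $t\geq s$ and $a(t)\leq j\leq b(t)$. Suppose that $\psi$ always vanishes at both ends of the window, that $\psi_j$ can increase only at rings at $j$, and that after each ring at $j$ it is at most $\theta$ times the previous value of $\max_i\psi_i$. Then
\[
\max_j\psi_j(t)\leq\theta^{\lfloor(t-s)/n\rfloor}\max_j\psi_j(s).
\]
\end{lem}
\begin{proof}
We first show that w.o.p., for each integer $i$, every $j$ with $a<j<b$ throughout $[i,i+n]$ has a ring in this interval. Choose $x,x'$ with $\nu(x,i)=\nu(x',i+n)=j$. Lemma~\ref{LemStat}, with $\e=1/1000$, gives $0=v(x'-x)+o(n+|x'-x|)$, so $x'-x=o(n)$. By the same lemma, $h^{1/2}-h^-$ increases by $v^2n/2+o(n)$ from $(x,i)$ to $(x',i+n)$. But $\eta^-\leq\eta^{1/2}\leq\eta^+$, so this difference depends on the position only through $\nu$. While $a<j<b$, its value at $\nu=j$ changes only at rings at $j$. Hence there was such a ring.

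The maximum of $\psi$ is non-increasing. During $[i,i+n]$, every $j$ in the final window has had a ring or has been an end of the window. From then on $\psi_j\leq\theta\max_l\psi_l(i)$.
\end{proof}

\begin{prop}\label{PropStructure}
Let $t_{\rm in}=\lceil4L/v\rceil$. For any initial configuration, w.o.p.:
\begin{itemize}
\item[(a)] $\eta^-_t\leq\eta_t\leq\eta^+_t$ for all $t\geq t_{\rm in}$;
\item[(b)] on every time interval of length $3T$ after $t_{\rm in}$, each of $a$, $b$, $m$ and $|\eta|$ varies by at most $L^{0.61}$;
\item[(c)] for all $t\geq t_0$, every vacant label is at most $\max_{[t-T,t]}m+\kappa$, and every occupied label is larger than $\min_{[t-T,t]}m-\kappa$.
\end{itemize}
\end{prop}
\begin{proof}
(a) We have $\eta\geq\tilde\eta$, with $\tilde\eta$ as in Corollary~\ref{CorForget} for $s=0$. The upper bound follows by reflection.

(b) By Lemma~\ref{LemStat}, $a$ and $b$ vary by at most $L^{0.605}$. Let $s\geq t_{\rm in}$ be an integer, and let $A$ be the maximum of $a$ on $[s,s+3T+1]$. Start another middle system at time $s$ with all labels occupied. By Lemma~\ref{LemFront} and \eqref{eqWindow}, it loses no vacant label on the right, and its shock label, initially $a(s)$, stays at most $A+\kappa$. So it loses at most $A-a(s)+\kappa$ occupied labels on the left. It dominates $\eta$, hence the same bound holds for $\eta$. With the reflected statement this controls $m$. Finally, $|\eta|=|\eta^+|-m+a$.

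(c) Fix integers $s\geq t_{\rm in}$ and $A$, and take $s$ as the starting time for $\cB$. Let $\chi_t$ be the indicator that $m\leq A$ throughout $[s,t]$, and set
\[
\psi_j(t)=\tau^{(j-a(s))/2}\big(\E[W_j(t)\chi_t\,|\,\cB]-\tau^{A-j}\big)_+.
\]
This vanishes at the ends because $M_a=m-a$ and $M_b=0$. The other hypotheses of Lemma~\ref{LemDecay} follow from \eqref{eqRing} and the properties of $\Pi$. Initially $\psi\leq\tau^{2L}$, while $T/n\gg L$. So w.o.p., for $t\in[s+T-1,s+T]$,
\[
\E[W_j(t)\chi_t\,|\,\cB]\leq\tau^{A-j}+e^{-L}.
\]
Use Markov's inequality at $j=A+\kappa$, and a union bound over $s$ and the polynomially many relevant $A$. The claim on occupied labels follows by reflection.
\end{proof}

\begin{lem}\label{LemCoalesce}
Let $\eta,\eta'$ lie between $\eta^-$ and $\eta^+$ at an integer time $s$, and let them use the same marks afterwards. W.o.p., if their shock labels agree throughout $[s,s+T]$, then $\eta_{s+T}=\eta'_{s+T}$.
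\end{lem}
\begin{proof}
The update of $M_j$ is monotone in $(M_{j-1},M_{j+1})$. So after a ring both $M_j$ and $M'_j$ lie between the updates of $\min\{M,M'\}$ and $\max\{M,M'\}$. Hence $|W_j-W'_j|$ also satisfies \eqref{eqRing}. Let $\chi_t$ be the indicator that $m=m'$ on $[s,t]$. While $\chi_t=1$, a deletion on the right changes $M$ and $M'$ by the same amount, so it does not increase $|W_j-W_j'|$. Thus Lemma~\ref{LemDecay} applies to $\tau^{(j-a(s))/2}\E[|W_j-W'_j|\chi_t\,|\,\cB]$. At time $s+T$ the expectations are w.o.p.\ at most $e^{-L}$.
\end{proof}

\subsection{Fluctuations of the boundary currents}
For $i\in\Z$, start a system empty at time $i-n$ and let it use only the marks of $\eta^-$ at positions at most $n^2$. Let $Y_i$ be the net number of particles which enter it at site $1$ during $[i,i+1]$. The sequence $(Y_i)$ is stationary, has bounded moments, and $Y_i$ depends only on the marks in $[0,n^2]\times[i-n,i+1]$. Define $Y_i^+$ by reflection, using the marks of $\eta^+$ near $L$. The two sequences are independent. By Corollary~\ref{CorForget} and finite speed, w.o.p.
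\begin{equation}\label{eqLocalCurrent}
h^-(0,i+1)-h^-(0,i)=2Y_i,\qquad h^+(L,i+1)-h^+(L,i)=2Y_i^+.
\end{equation}
In particular $\E Y_i=\rho_-(1-\rho_-)+\Or(L^{-10})$, and similarly for $Y_i^+$. Note also that
\begin{equation}\label{eqa}
2a(t)=h^-(0,t)-h^+(L,t)+L-2|\eta^+_t|.
\end{equation}

\begin{prop}\label{PropCLT}
The process $-(a(t_0+tL^2)-a(t_0))/(vL)$, $t\geq0$, converges in law, locally uniformly, to a Brownian motion with drift $u$ and variance $2D$ per unit time.
\end{prop}
\begin{proof}
Let $\ell=\lfloor L^{1/4}\rfloor$. We first show that
\begin{equation}\label{eqVar}
\operatorname{Var}(Y_0+\cdots+Y_{\ell-1})=\rho(1-\rho)v\ell+o(\ell).
\end{equation}
Replacing $\alpha$ by $\alpha_\rho$ changes the sum with probability $\Or(\ell/L)$, hence by $o(\ell^{1/2})$ in the second moment norm. By \eqref{eqLocalCurrent} and finite speed, we may then replace the sum by $(h(0,\ell)-h(0,0))/2$, where $h$ is the stationary Bernoulli system of density $\rho$ on the half-line. Write
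\[
h(0,\ell)-h(0,0)=\big[h(\lfloor v\ell\rfloor,\ell)-h(0,0)\big]-\big[h(\lfloor v\ell\rfloor,\ell)-h(0,\ell)\big].
\]
The second bracket has variance $4\rho(1-\rho)\lfloor v\ell\rfloor$. Split the first one along the characteristic $x=vt$, at the times $s_i=\ell(1+c)^{-i}\geq1$, with $c>0$ small. By finite speed, the piece ending at $s_i$ agrees with an increment of stationary ASEP on $\Z$, except with probability exponentially small in $s_i$. By (R2) its standard deviation is $\Or(s_i^{1/3})$. So the first bracket has standard deviation $\Or(\ell^{1/3})$, which proves \eqref{eqVar}.

Divide time into blocks of length $\ell$ separated by gaps of length $n+1$. The block sums are i.i.d., and so are the gap sums. Over a time $\Or(L^2)$ the latter have total variance $\Or(L^2n^2/\ell)=o(L^2)$, so after centering they are negligible by Kolmogorov's inequality. The block sums have fourth moments $\Or(\ell^4)$ and satisfy Lyapunov's condition. By the invariance principle for triangular arrays, $L^{-1}\sum_{0\leq i<tL^2}(Y_i-\E Y_i)$ converges to a Brownian motion of variance $\rho(1-\rho)v=Dv^2$. The same holds, independently, for $Y^+$. We conclude by \eqref{eqa}, Lemma~\ref{LemStat} for $|\eta^+|$, and
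\[
\rho_+(1-\rho_+)-\rho_-(1-\rho_-)=(\rho_+-\rho_-)(1-\rho_--\rho_+)=(vu+o(1))/L.\qedhere
\]
\end{proof}

For the convergence in total variation we have to shift the window by an exact amount.

\begin{prop}\label{PropShift}
Let $t_1=t_0+\lfloor L^{1.9}\rfloor$, and let $d$ be an integer determined by the marks before $t_0$, with $|d|\leq L^{3/4}$. There is a coupling of two copies of the marks with the following properties. They agree outside $[t_0,t_1]$, and the marks after $t_1$ are independent of all earlier ones. With probability tending to one, $\eta^-_{t_1}$ and $\eta^+_{t_1}$ are the same in both copies, and $a(t_1)-a'(t_1)=d$.
\end{prop}
\begin{proof}
Add one up-mark at position $0$, at a uniform time in $(0,1)$, and let $\Delta$ be the resulting change of $Y_0+\cdots+Y_n$. No other $Y_i$ is affected. The law of the augmented marks has density $N/\alpha$, where $N$ counts the up-marks of $\eta^-$ at $0$ during $(0,1)$. So \eqref{eqLocalCurrent} still holds for them w.o.p. One added up-mark raises $h^-$ by $0$ or $2$ at each later point, hence $\Delta\in\{0,1\}$ w.o.p.

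Now increase $\alpha$ by $1/L$. By the formula for $\E Y_0$ and $\rho<1/2$, this increases $\E Y_0$ by at least $c/L$ for some $c>0$. Expanding in the number of additional marks and using stationarity, the increase equals $\E\Delta/L+\Or(n^2/L^2)$. Therefore
\begin{equation}\label{eqPivotal}
\Pb(\Delta=1)\geq c/2\quad\text{for large }L.
\end{equation}

Let $i_l=t_0+3nl$, for those $l\geq1$ with $i_l\leq t_1-2T$. Call the up-marks of $\eta^-$ at $0$ during $(i_l,i_l+1)$ the $l$-th cell, and let $\cG$ be generated by all other marks before $t_1$. The sum $\xi_l=Y_{i_l}+\cdots+Y_{i_l+n}$ depends on no cell but the $l$-th. So the $\xi_l$ are independent given $\cG$, and the variables
\[
w_l=\sum_{y\in\Z}\min\{\Pb(\xi_l=y|\cG),\,\Pb(\xi_l=y+1|\cG)\}
\]
are i.i.d. Let $F$ be the event that the cell has at most $N_0$ points and that adding a uniform point raises $\xi_l$ by one. By \eqref{eqPivotal}, $\Pb(F)\geq c/4$ for a large constant $N_0$. Further, $\Pb(F,\xi_l=y|\cG)$ is bounded both by $\Pb(\xi_l=y|\cG)$ and by $\alpha^{-1}(N_0+1)\Pb(\xi_l=y+1|\cG)$. So $\E w_l$ is bounded below, and $\sum_lw_l\geq L^{1.8}$ with probability tending to one.

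By~\cite[Corollary~1.6]{MR07}, for a sum $S=\sum_l\xi_l$ of independent integer variables, the laws of $S$ and $S+1$ are within $(\sum_lw_l)^{-1/2}$ in total variation. Thus, given $\cG$, the laws of $S$ and $S+d$ are within $L^{3/4-0.9}$. Couple the cells of the two copies, given $\cG$, so that $S-S'=d$ with probability tending to one.

The remaining $Y_i$ with $i<t_1$ and the $Y_i^+$ with $i<t_1$ are $\cG$-measurable. By Corollary~\ref{CorForget} and reflection, $\eta^\pm_{t_1}$ agree w.o.p.\ with functions of the marks in $[t_1-T,t_1]$, which are $\cG$-measurable too. The claim now follows from \eqref{eqLocalCurrent} and \eqref{eqa}.
\end{proof}

\subsection{Heights at times of order \texorpdfstring{$L$}{L}}
Here the rates are either fixed or as in \eqref{eqCritical}. Put
\[
v_-=1-2\rho_-,\quad v_+=2\rho_+-1,\quad \lambda_\pm=(1-v_\pm^2)/2.
\]
We write $\lesssim$ for an inequality up to an error which is $o(L)$ in probability, and similarly $\gtrsim$ and $\simeq$.

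\begin{prop}\label{PropHydro}
Take any initial height, and times $0\leq s<t=\Or(L)$.
\begin{itemize}
\item[(a)] If $|x-y|\leq t-s$, then $h(x,t)\lesssim h(y,s)+\frac{t-s}2+\frac{(x-y)^2}{2(t-s)}$.
\item[(b)] If $\rho_-<1/2$, then $h(0,t)\lesssim h(0,s)+\lambda_-(t-s)$.
\item[(c)] Assume \eqref{eqCritical}, or fixed rates with $\rho_-+\rho_+<1$. Then, simultaneously for all $t\leq CL$ with $C$ fixed,
\[
h(0,t)\gtrsim\lambda_-t+\min_y\{h(y,0)+v_-y\}.
\]
For each $t\geq L/v_-$ this holds with $\simeq$.
\end{itemize}
\end{prop}
\begin{proof}
(a) Move $x,y$ into $[\e L,(1-\e)L]$, at a cost $\Or(\e L)$. Cut the segment from $(y,s)$ to $(x,t)$ into boundedly many pieces of duration at most $\e L/(2V)$. At the starting point $z$ of a piece, bound $h$ by $h(z)+|\cdot-z|$. By finite speed, (R1) bounds the height at the end of the piece. Add the bounds and let $\e\to0$.

(b) We may assume $t-s\leq L/(2V)$. Bound $h(x,s)$ by $h(0,s)+x$, the height of the empty configuration. By finite speed the right boundary plays no role, so Corollary~\ref{CorForget} and Lemma~\ref{LemStat} give the claim.

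(c) Denote the minimum by $c$, so that $h(x,0)\geq c-v_-x$. Take $s_-=\rho_-$ and $s_+=\max\{\rho_+,1-\rho_-\}$. By Lemma~\ref{LemStat} we can normalize $h^{s_+}$ so that $h^{s_+}(\cdot,0)\leq h(\cdot,0)$ and $h^{s_+}(x,t)\simeq c-v_-x+\lambda_-t$. Let $\hat h$ be the middle system started from $h^{s_+}$. Since $\beta_{s_+}\leq\beta$, we have $h\geq\hat h$. The ends $a,b$ move only by $o(L)$. So by Lemma~\ref{LemFront} there are only $o(L)$ vacant labels, and none of them reaches the right end. Therefore $\hat h(L,t)=h^{s_+}(L,t)$ and $\hat h(0,t)=h^{s_+}(0,t)-2K(t)\simeq c+\lambda_-t$.

For the upper bound let $y$ be a minimizer. By (a), $h(0,y/v_-)\lesssim c+\lambda_-y/v_-$. Then apply (b).
\end{proof}

\subsection{Verification of Assumptions~\ref{A1}--\ref{A2}}
\begin{proof}[Proof of Theorem~\ref{ThmShock}]
We use the labels between $\eta^-$ and $\eta^+$, and put $\tilde K=K/(vL)$. By Proposition~\ref{PropHydro}(c) and its reflection, $h(L,t_{\rm in})-h(0,t_{\rm in})\simeq c_+-c_-$, with $c_\pm$ computed from $\eta_0$. Since $K=|\eta^+|-|\eta|$, this gives $\tilde K(t_{\rm in})\to x$ in probability. By Proposition~\ref{PropStructure}(b), also $\tilde K(t_0)\to x$.

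By Proposition~\ref{PropStructure}(b) and (c), w.o.p.\ for all $t\geq t_0$, the labels below $m-L^{2/3}$ are vacant and those above $m+L^{2/3}$ are occupied. Together with \eqref{eqWindow} and Lemma~\ref{LemStat}, this shows that $h$ is within $\Or(L^{2/3})$ of a function with slope $v$ to the left of $K/v$ and slope $-v$ to its right. Hence
\begin{equation}\label{eqxK}
x_L(\eta_t)=\tilde K(t)+\Or(L^{-1/3}).
\end{equation}
Moreover, with $\e=L^{-1/4}$ we have $0\leq\tilde K\leq1+\e$. In the identity $K=m-a$, the term $m$ increases only when $\tilde K\leq\e$ and decreases only when $\tilde K\geq1-\e$.

Let $z$ be the Skorokhod reflection in $[0,1]$ of the path $\min\{\tilde K(t_0),1\}-(a(t)-a(t_0))/(vL)$. While $\tilde K-z>2\e$, $\tilde K$ is not pushed up and $z$ is not pushed down, so the difference does not increase. The case $z-\tilde K>2\e$ is symmetric. All jumps are $\Or(1/L)$, so $|\tilde K-z|\leq3\e$. The reflection map is continuous in the uniform norm~\cite{KLRS07}. By Proposition~\ref{PropCLT} we get
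\begin{equation}\label{eqKconv}
\big(\tilde K(t_0+tL^2)\big)_{t\geq0}\Rightarrow(Z_t)_{t\geq0}
\end{equation}
locally uniformly. With \eqref{eqxK} this is the first claim.

Since $Z_t\in(0,1)$ a.s., with probability tending to one $m$ is constant on $[tL^2-T,tL^2]$. By Proposition~\ref{PropStructure}(c), all labels up to $m-\kappa$ are then vacant, and all labels above $m+\kappa$ are occupied. By Hoeffding's inequality for $\eta^-$ and $\eta^+$, w.o.p.\ every interval of length $(\log L)^3$ contains more than $2\kappa+1$ discrepancies. This is the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmRelax}]
Assumption~\ref{A1} is contained in Theorem~\ref{ThmShock}. For Assumption~\ref{A2}, let $x_L(\eta_0)$ and $x_L(\eta'_0)$ tend to $x\in(0,1)$. We couple the two processes so that they meet within a time $o(L^2)$, with probability tending to one.

\emph{Step 1: equal numbers of particles.} Run the processes independently, and let $\sigma$ be the first time after $t_0$ with $|\eta_\sigma|=|\eta'_\sigma|$. The difference $|\eta|-|\eta'|$ has jumps $\pm1$. By \eqref{eqKconv}, after rescaling it converges to a multiple of the difference of two independent copies of $Z$ started at $x$. This difference changes sign immediately. So $\sigma/L^2\to0$, and $x_L(\eta_\sigma),x_L(\eta'_\sigma)\to x$, in probability.

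Call a configuration \emph{stable} if, starting from it, the numbers of particles at times $0$ and $t_0$ differ by more than $L^{0.61}$ with probability at most $1/L$. By Proposition~\ref{PropStructure}(b) and the strong Markov property, $\eta_\sigma$ and $\eta'_\sigma$ are stable with probability tending to one. We restart at $\sigma$ with new marks. Thus we may assume that $\eta_0,\eta_0'$ are stable and have the same number of particles.

\emph{Step 2: equal shock labels.} Use the same marks up to time $t_0$. With probability tending to one, both configurations then lie between $\eta^-$ and $\eta^+$, and $d=m(t_0)-m'(t_0)=|\eta'_{t_0}|-|\eta_{t_0}|$ satisfies $|d|\leq L^{3/4}$. On the complementary event set $d=0$. Continue with the coupling of Proposition~\ref{PropShift}.

Each copy has the correct law. By \eqref{eqKconv}, in each copy $\tilde K=x+o(1)$ throughout $[t_0,t_1+T]$, in probability. Since $0<x<1$, with probability tending to one $m$ and $m'$ are constant on this interval. At time $t_1$ the outer configurations agree, and
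\[
K(t_1)-K'(t_1)=(m-m')-(a(t_1)-a'(t_1))=0.
\]
After shifting the labels of the second copy by $d$, the two copies have the same window and the same shock label.

\emph{Step 3: coalescence.} After $t_1$ the marks are common, and the shock labels agree up to time $t_1+T$. By Lemma~\ref{LemCoalesce}, $\eta_{t_1+T}=\eta'_{t_1+T}$ with probability tending to one. Since $t_1+T=o(L^2)$, Assumption~\ref{A2} holds.
\end{proof}

\section{Derivation of the cutoff time}\label{sectCutoff}
By reflection we may assume $\rho_-+\rho_+<1$. Then $0\leq v_+<v_-$ and
\begin{equation}\label{eqtstar}
t_*=\frac{2v_-L}{\lambda_+-\lambda_-}=\frac{4v_-L}{v_-^2-v_+^2}\geq\frac{4L}{v_-}.
\end{equation}
Note that $t_*/L$ is continuous and strictly increasing in $\rho_-$.

\begin{prop}\label{PropFull}
Start from the full configuration, $h(x,0)=-x$, and let $t/L$ be fixed. Then
\begin{align}
h(0,t)&\simeq\lambda_-t+(v_--1)L&&\text{if }t\geq L/v_-,\label{eqF1}\\
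h(L,t)&\lesssim\lambda_-t+(2v_--1)L&&\text{if }t\geq2L/v_-,\label{eqF2}\\
h(L,t)&\simeq\lambda_+t-L&&\text{if }t<t_*.\label{eqF3}
\end{align}
\end{prop}
\begin{proof}
Proposition~\ref{PropHydro}(c) gives \eqref{eqF1}. Part (a), applied from $(0,t-L/v_-)$ to $(L,t)$, then gives \eqref{eqF2}. The upper bound in \eqref{eqF3} is the reflection of part (b) if $\rho_+>1/2$. If $\rho_+=1/2$, it is part (a) with $x=y=L$.

For the lower bound, normalize $h^+$ so that $h^+(x,t)\simeq\lambda_+t-L+v_+(L-x)$, and let $t'=(v_--v_+)L/(\lambda_+-\lambda_-)$. We have $h\gtrsim h^+$ at time $0$. By Proposition~\ref{PropHydro}(c), we also have $h(0,t)\gtrsim h^+(0,t)$ simultaneously for all $t\leq t'$. The marks at positions $1,\ldots,L$ preserve the order, because $\beta_{\rho_+}\leq\beta$. Hence $h\gtrsim h^+$ everywhere up to time $t'$.

At time $t'$ start the middle system $\hat h$ for $s_\pm=\rho_\pm$ from $h^+$. Then $h\gtrsim\hat h$ at all later times. By Lemma~\ref{LemStat},
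\[
a(t)\simeq a(t')-\tfrac12(\lambda_+-\lambda_-)(t-t'),\qquad b(t)\simeq a(t)+\tfrac12(v_-+v_+)L.
\]
By Lemma~\ref{LemFront}, the vacant labels stay below $a(t')+o(L)$. The end $b$ reaches this level only at time $t'+(v_-+v_+)L/(\lambda_+-\lambda_-)+o(L)=t_*+o(L)$. Until then $\hat h(L,t)=h^+(L,t)$, which proves \eqref{eqF3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmCutoff}]
\emph{Upper bound.} Fix $s\in(\rho_-,1-\rho_+)$, and let $t_*'>t_*$ be the time \eqref{eqtstar} with $\rho_-$ replaced by $s$. Since $d_L$ is non-increasing, it suffices to consider $t=(1+\e)t_*<t_*'$. Let $\eta^1$ and $\eta^2$ be the open ASEP started empty and full, and let $\eta^3$ start full and use the rate $\alpha_s$ in place of $\alpha$. Use \eqref{eqF3} for $h^3$ and \eqref{eqF2} for $h^2$. This gives
\[
h^3(L,t)-h^2(L,t)\gtrsim(\lambda_+-\lambda_-)(t-t_*)=2\e v_-L.
\]
The difference $h^3-h^2$ is non-increasing in the position, so with probability tending to one it exceeds $\kappa$ everywhere. By Lemma~\ref{LemOvertake}, $\eta^1_t=\eta^2_t$. Every other initial configuration stays between these two, hence $d_L(t)\to0$.

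\emph{Lower bound.} By \eqref{eqF1} and \eqref{eqF3}, for $L/v_-\leq t<t_*$ the system started full satisfies
\begin{equation}\label{eqMass}
L-2|\eta_t|=h(L,t)-h(0,t)\simeq v_-L-(\lambda_+-\lambda_-)(t_*-t).
\end{equation}
Between the times $(1-\e')t_*$ and $(1+\e')t_*$ the number of particles changes by $\Or(\e'L)$, and at the later time the law is within $o(1)$ of $\mu_L$. As $\e'>0$ is arbitrary, $|\eta|/L\to\rho_-$ in probability under $\mu_L$. By \eqref{eqMass}, for small $\e$ the limit of $|\eta_t|/L$ at $t=(1-\e)t_*$ is strictly larger. Therefore $d_L((1-\e)t_*)\to1$, and larger $\e$ are covered by monotonicity.
\end{proof}

\end{document}
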